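\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsfonts, amssymb, amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\CA{{\mathcal A}} \newcommand\CB{{\mathcal B}}
\newcommand\CC{{\mathcal C}} \newcommand\DD{{\mathcal D}}
\newcommand\CF{{\mathcal F}} \newcommand\CG{{\mathcal G}}
\newcommand\CK{{\mathcal K}} \newcommand\CL{{\mathcal L}}
\newcommand\CM{{\mathcal M}} \newcommand\CO{{\mathcal O}}
\newcommand\CQ{{\mathcal Q}} \newcommand\CT{{\mathcal T}}
\newcommand\CW{{\mathcal W}}
\newcommand\fg{{\mathfrak g}} \newcommand\fm{{\mathfrak m}}
\newcommand\fL{{\mathfrak L}} \newcommand\FN{{\mathfrak N}}
\newcommand\FNt{\widetilde{\FN}} \newcommand\St{\widetilde S}
\newcommand\BBC{{\mathbb C}} \newcommand\BBF{{\mathbb F}}
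\newcommand\BBP{{\mathbb P}} \newcommand\BBQ{{\mathbb Q}}
\newcommand\BBR{{\mathbb R}} \newcommand\BBZ{{\mathbb Z}}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Mat}{Mat}

\begin{document}

\title[Stable sheaves on Springer fibres]{Stable sheaves on Springer fibres
and Kazhdan--Lusztig cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Bogomolov inequality for semistable sheaves of top dimension on a
Springer fibre of a complex semisimple group, and we determine when equality
holds. The stable sheaves that attain equality represent elements of Lusztig's
canonical bases and correspond to the finite-dimensional irreducible modules of
a finite $W$-algebra. As an application, we recover the special nilpotent
orbits, the Kazhdan--Lusztig left cells, and Lusztig's finite groups from the
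stable sheaves whose Hilbert polynomial is a monomial.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a complex semisimple group with Weyl group $W$ and nilpotent cone
$\FN$. The Steinberg variety $Z$ maps to $\FN$, and its fibre over $e$ is the
square of the Springer fibre $\CB_e$. The top Borel--Moore homology of $Z$ is
the group algebra of $W$, and so it has two bases: the irreducible components
of $Z$ and the Kazhdan--Lusztig basis. Kazhdan and Lusztig \cite{KL80}
conjectured that in type $A$ the components of $\CB_e$ give the basis of a left
cell module. In other types components and cells already differ in number, and
Williamson \cite{W} showed that the two bases differ for $SL_{12}$. This leaves
the problem of finding the cells, and the Kazhdan--Lusztig basis, in the
geometry of $\CB_e$.

The same problem arises in $K$-theory. The equivariant $K$-group of $Z$ is the
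extended affine Hecke algebra \cite{KL87}. Douglass and R\"ohrle \cite{DR}
extended this description to generalized Steinberg varieties and carried
Kazhdan--Lusztig bases over to their $K$-groups from the Hecke algebra. Lusztig
\cite{Lu} proposed a canonical basis for the $K$-group of $\CB_e$.
Bezrukavnikov and Mirkovi\'c \cite{BM} showed that this basis consists of the
simple objects for an ``exotic'' $t$-structure, and Bezrukavnikov \cite{B}
proved the analogous statement for $Z$. These $t$-structures are defined
through an action of the affine braid group or through modular representations,
and their simple objects are in general complexes.

We show that the part of the canonical basis that belongs to the finite Weyl
group is determined by the projective geometry of $\CB_e$ alone. Components
have to be replaced by stable sheaves. Set $d=\dim\CB_e$ and polarize $\CB_e$
by any ample line bundle on the flag variety. If $\CF$ is a slope semistable
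sheaf on $\CB_e$ with Hilbert polynomial
$P_\CF(t)=c\,(t^d+d\nu t^{d-1}+\cdots)$, where $c>0$, then we prove that
\[
P_\CF(t)\leq c\,(t+\nu)^d\qquad\text{for } t\gg0.
\]
This is a Bogomolov inequality on a scheme that is usually reducible and
singular. Our main result, Theorem~\ref{thm:main}, also identifies the stable
sheaves that attain equality: they are exactly the simple exotic sheaves whose
dimension polynomials have the least possible degree.

For $\nu=0$ the outcome is as follows. Let $Y_e$ be the set of stable sheaves
on $\CB_e$ whose Hilbert polynomial is a multiple of $t^d$. Then $Y_e$ is
finite and independent of the polarization. It is non-empty if and only if $e$
is special, and in that case the orbits of the centralizer of $e$ on $Y_e$
correspond to the left cells in the two-sided cell of $e$. Other slopes account
for all finite-dimensional irreducible modules of the $W$-algebra of $e$ with
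regular rational central character. The theorem does not describe the remaining
elements of the canonical basis.

The closest earlier work is that of Anno, Bezrukavnikov, and Mirkovi\'c
\cite{ABM}, who placed the exotic $t$-structures in a family of Bridgeland
stability conditions, and that of Bezrukavnikov and Losev \cite{BL}, who
related the degrees of dimension polynomials to cells and to $W$-algebras. The
$W$-algebra modules with integral central character were classified by Losev
and Ostrik \cite{LO}. We rely on these papers for the representation theory.
What is new here is the inequality and the characterization by stability.

The proof adapts the Higgs--de Rham flow of Lan, Sheng, and Zuo \cite{LSZ},
which Langer \cite{La15} used to prove Bogomolov's inequality for Higgs
sheaves. In characteristic $p$ we pass from a semistable sheaf to a
$\DD$-module and then degenerate back to a semistable sheaf. The multiplicity
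grows by a power of $p$ in this process. We remove that power by the mechanism
behind Premet's proof of the Kac--Weisfeiler conjecture \cite{Pr}, and then
apply boundedness.

The main theorem is stated in \S\ref{sec:main}. In \S\ref{sec:proof} it is
deduced from two results whose proofs are postponed. The applications to
$W$-algebras and cells are in \S\ref{sec:cells}, and the two postponed proofs
are in \S\ref{sec:sheaves} and \S\ref{sec:sharp}.

\subsection{Notation and conventions}

We take $G$ to be simply connected, and we fix a split form of $G$ over $\BBZ$.
Let $X$ be the weight lattice and let $\rho$ be half the sum of the positive
roots. The Killing form identifies the Lie algebra $\fg$ with $\fg^*$. Let
$\CB$ be the flag variety, set $\FNt=T^*\CB$, and let
\[
\pi\colon\FNt\to\FN\qquad\text{and}\qquad q\colon\FNt\to\CB
\]
be the projections. For $\lambda$ in $X$, let $\CL_\lambda$ denote the
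corresponding line bundle on $\CB$ or on $\FNt$, normalized to be ample when
$\lambda$ is strictly dominant. Central characters are labelled so that the
trivial module has central character $\rho$.

Fix a nilpotent element $e$ that is not regular. After conjugating, we may
assume that $e$ belongs to an $\mathfrak{sl}_2$-triple defined over $\BBQ$. Let
$\xi$ be the linear form $(e,\cdot\,)$, and let $\CB_e=\pi^{-1}(e)$ be the
scheme-theoretic fibre. Set
\[
n=\dim\CB,\qquad d=\dim\CB_e,\qquad m=n-d=\tfrac12\dim Ge.
\]
Let $\Coh_e$ be the category of coherent sheaves on $\FNt$ that are supported
set-theoretically on $\CB_e$, and let $D_e$ be its bounded derived category.
The functor $q_*$ is exact on $\Coh_e$ and has coherent values.

Finally, fix a strictly dominant weight $\omega$ and write
$\CF(t)=\CF\otimes\CL_{t\omega}$. We write $h^i$ for $\dim H^i$ and $\chi$ for
the Euler characteristic. Polynomials in $t$ are ordered by their values for
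$t\gg0$.

\section{Statement of the main theorem}\label{sec:main}

\subsection{Semistable sheaves}

For $\CF$ in $D_e$ there is a polynomial $E_\CF$ on $X\otimes\BBR$, of degree
at most $d$, such that $E_\CF(\lambda)=\chi(\CF\otimes\CL_\lambda)$ for
$\lambda$ in $X$. The Hilbert polynomial of $\CF$ is $P_\CF(t)=E_\CF(t\omega)$.
If $\CF$ is a sheaf of dimension $d$, then there is a unique expression
\[
P_\CF(t)=c\,(t+\nu)^d+\Delta_\CF(t+\nu)\qquad\text{with}\quad
\deg\Delta_\CF\leq d-2.
\]
We call $c=c(\CF)$ the \emph{multiplicity}, $\nu=\nu(\CF)$ the \emph{slope},
and $\Delta_\CF$ the \emph{defect} of $\CF$. The defect is unchanged when $\CF$
is replaced by $\CF(1)$.

Our notions of stability are those of \cite{HL}. A sheaf $\CF$ of dimension $d$
is \emph{slope semistable} if it is pure and $\nu(\CF')\leq\nu(\CF)$ for every
non-zero subsheaf $\CF'$. It is \emph{stable} if, in addition, the inequality
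is strict whenever $c(\CF')<c(\CF)$. It is \emph{Gieseker semistable} if it is
pure and $P_{\CF'}/c(\CF')\leq P_\CF/c(\CF)$ for every non-zero subsheaf
$\CF'$. The slope semistable sheaves of slope $\nu$ are the iterated extensions
of Gieseker semistable sheaves of slope $\nu$. Functions on $\FN$ act by
scalars on a stable sheaf in $\Coh_e$, so such a sheaf lives on the scheme
$\CB_e$.

Call a sheaf in $\Coh_e$ \emph{extremal} if it is slope semistable of dimension
$d$ and its defect is zero.

\subsection{Exotic sheaves}

An \emph{alcove} is a connected component of the complement in $X\otimes\BBR$
of the hyperplanes on which some coroot takes an integer value. To each alcove
$A$, Bezrukavnikov and Mirkovi\'c \cite[\S1.8]{BM} attach a bounded
$t$-structure on $D_e$. We use the normalization in \cite{ABM,BL}, which is
recalled in Theorem~\ref{thm:bmr}. Let $\CA_A$ be the heart and let $H^i_A$ be
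the cohomology functors. The category $\CA_A$ has finite length and finitely
many simple objects. Their classes form a basis of $K(\CB_e)$, the
\emph{canonical basis} attached to $A$. For the fundamental alcove it is the
specialization of the basis proposed in \cite{Lu}.

Let $\beta$ be in $X\otimes\BBQ$. For small $\epsilon>0$ the points
$\beta\pm\epsilon\omega$ lie in alcoves $A_\beta^\pm$, and these alcoves do not
depend on $\omega$. Let $\ord_\beta\CF$ be the order of vanishing of $E_\CF$ at
$\beta$. Define $\CC_\beta$ to be the full subcategory of $\CA_{A^+_\beta}$
whose objects satisfy $\ord_\beta\CF\geq d$. Equivalently,
$\lambda\mapsto E_\CF(\beta+\lambda)$ is homogeneous of degree $d$. We will see
after Lemma~\ref{lem:pos} that $\CC_\beta$ is a Serre subcategory. Hence the
classes of its simple objects belong to the canonical basis attached to
$A_\beta^+$.

\subsection{The inequality and the case of equality}

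\begin{theorem}\label{thm:main}
Let $\nu$ be a rational number and set $\beta=-\nu\omega$.
\begin{enumerate}
\item Every slope semistable sheaf $\CF$ of dimension $d$ in $\Coh_e$ satisfies
$\Delta_\CF\leq0$.
\item The extremal sheaves of slope $\nu$ are exactly the non-zero objects of
$\CC_\beta$. They are Cohen--Macaulay.
\item The stable extremal sheaves of slope $\nu$ are exactly the simple objects
of $\CC_\beta$. In particular, there are finitely many of them, and their
classes are distinct elements of a canonical basis of $K(\CB_e)$.
\end{enumerate}
\end{theorem}

When $e=0$ the fibre is $\CB$. The leading term of the inequality then follows
from the classical Bogomolov inequality and the Hodge index theorem, and
$\CL_{-\rho}$ is extremal of slope $0$. The restriction to dimension $d$ is
needed. For $G=SL_3$, $e=0$, and $\omega=\rho$, the structure sheaf of a smooth
hyperplane section of $\CB$ is stable, and its Hilbert polynomial is
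$(t+1)^3-t^3=3(t+\frac12)^2+\frac14$.

When $e$ is subregular, the sheaves $\CO_{\BBP^1}(-1)$ on the components of
$\CB_e$ are stable and extremal of slope $0$. In general a stable extremal
sheaf can have reducible support. Take $G=SL_4$, $\omega=\rho$, and $e$ of
Jordan type $(2,2)$. The reduced fibre is the union of $\BBP^1\times\BBP^1$ and
the Hirzebruch surface $\BBF_2$ along a rational curve. Its structure sheaf has
Hilbert polynomial
\[
(t+1)^2+(t+1)(3t+1)-(2t+1)=4(t+\tfrac12)^2.
\]
The ideal sheaves of the two components have slopes $0$ and $\frac13$, so the
structure sheaf is stable and extremal.

\section{The proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first recall the passage to characteristic $p$ and Langer's boundedness
theorem, and we state the two results that are proved later. We then treat the
three assertions of the theorem in turn.

Throughout, $p$ is a large prime, $k=\overline\BBF_p$, and $\Coh_e(k)$ is the
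analogue of $\Coh_e$ over $k$. The varieties $\CB$ and $\FNt$ and the element
$e$ are defined over $\BBF_p$, so we identify them with their Frobenius twists.

Any finite collection of objects and morphisms in $D_e$ is defined over a
finitely generated subring $R$ of $\BBC$. For all large $p$ there is a
homomorphism $R\to k$, and base change along it gives a \emph{reduction}
$\CF_k$ of each object $\CF$ in the collection. In each argument we tacitly
invert finitely many elements of $R$. By generic flatness we may then assume
that $E_{\CF_k}=E_\CF$, and that $\CF$ is zero, is a sheaf, or is a
Cohen--Macaulay sheaf of dimension $d$ if and only if the same holds for
$\CF_k$. Gieseker semistability is open in flat families (see
\cite[\S2.3]{HL}), so we may also assume that $\CF_k$ is slope semistable when
$\CF$ is.

Let $\DD$ be the sheaf of crystalline differential operators on the line bundle
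$\CL_{-\rho}$ over $\CB_k$. It is generated by $\CO_{\CB_k}$ and $\fg_k$. A
module has \emph{generalized $p$-character $\xi$} if $x^p-x^{[p]}-\xi(x)^p$
acts nilpotently for every $x$ in $\fg_k$. The next theorem collects results
from \cite[\S5]{BMR} and \cite[\S1]{BM}. See also \cite[\S2.3]{BL}.

\begin{theorem}[Bezrukavnikov--Mirkovi\'c--Rumynin,
Bezrukavnikov--Mirkovi\'c]\label{thm:bmr}
There is an equivalence $\Psi$ from $\Coh_e(k)$ to the abelian category of
$\CO$-coherent $\DD$-modules with generalized $p$-character $\xi$, with the
following properties.
\begin{enumerate}
\item If $\Fr$ is the Frobenius morphism of $\CB_k$, then
$\Fr_*\Psi\CG\cong(q_*\CG)^{\oplus p^n}$.
\item Suppose $\lambda$ is in $X$ and $\lambda/p$ lies in the alcove $A$. Then
$\CG\mapsto R\Gamma(\Psi\CG\otimes\CL_\lambda)$ is an equivalence from
$D^b\Coh_e(k)$ to the bounded derived category of finite-dimensional
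$\fg_k$-modules with central character $\lambda$ and generalized $p$-character
$\xi$. It takes the reduction of an object of $\CA_A$ to a module in degree
zero.
\end{enumerate}
\end{theorem}

The first property holds because the Azumaya algebra $\DD$ is pulled back from
$\FN$, so its splitting bundle near $\CB_e$ may be taken to be trivial.
Together with the projection formula it gives
\begin{equation}\label{eq:euler}
\chi(\Psi\CG\otimes\CL_\lambda)=p^nE_\CG(\lambda/p)
\end{equation}
for $\lambda$ in $pX$. Both sides are polynomials, so \eqref{eq:euler} holds
for all $\lambda$ in $X$. For $\CF$ in $D_e$, apply the second property to the
objects $H_A^i(\CF)$. We obtain
\begin{equation}\label{eq:dim}
h^i(\Psi\CF_k\otimes\CL_\lambda)=p^nE_{H^i_A(\CF)}(\lambda/p)
\qquad\text{whenever }\lambda/p\in A.
\end{equation}

The use of harmonicity in the next lemma goes back to \cite{ABM}.

\begin{lemma}\label{lem:pos}
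Let $\CF$ be a non-zero object of $\CA_{A_\beta^+}$. Then $E_\CF\ne0$, and the
lowest non-zero homogeneous component $Q$ of
$\lambda\mapsto E_\CF(\beta+\lambda)$ satisfies $Q(\omega)>0$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:bmr} and \eqref{eq:dim}, $E_\CF$ is positive at the points
$\lambda/p$ of $A_\beta^+$ for all large $p$. Thus $E_\CF$ is non-zero and is
non-negative on $A_\beta^+$, and so $Q$ is non-negative on the dominant
chamber. The Riemann--Roch theorem gives
\[
E_\CF(\lambda)=\int_\CB \exp(c_1(\CL_\lambda))\,
\operatorname{ch}(q_*\CF)\operatorname{td}(\CB).
\]
Applying the $W$-invariant Laplacian in $\lambda$ multiplies the integrand by
the class of an invariant quadratic form, and this class is zero in
$H^4(\CB,\BBR)$. Hence $E_\CF$ is harmonic, and so is $Q$. By the minimum
principle, $Q$ has no zero in the open dominant chamber.
\end{proof}

The lemma shows that lowest terms cannot cancel. So in a short exact sequence
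in $\CA_{A_\beta^+}$, the value of $\ord_\beta$ on the middle term is the
smaller of its values on the outer terms. It follows that $\CC_\beta$ is a
Serre subcategory.

The next observation is standard (compare \cite{MR}). By a \emph{first order
operator} on a sheaf $\CM$ we mean an endomorphism $D$ of the underlying sheaf
of vector spaces such that $D(fu)=fD(u)+\partial(f)u$ for some vector field
$\partial$, which may be zero.

\begin{lemma}\label{lem:hn}
Let $\CM$ be a coherent sheaf with projective support. If $\CM$ is not pure,
let $\CM'$ be its largest subsheaf of smaller dimension. If $\CM$ is pure, let
$\CM'$ be its maximal destabilizing subsheaf, in the slope or the Gieseker
sense. Then every first order operator on $\CM$ preserves $\CM'$.
\end{lemma}

\begin{proof}
The induced map $\CM'\to\CM/\CM'$ is $\CO$-linear, and in each case
$\operatorname{Hom}(\CM',\CM/\CM')=0$.
\end{proof}

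Applying the lemma to the linear functions on $\fg^*$, we see that a sheaf
$\CF$ in $\Coh_e$ or $\Coh_e(k)$ is semistable, in either sense, if and only if
$q_*\CF$ is. So the following case of \cite[Theorem~4.4]{La04} applies to our
sheaves.

\begin{theorem}[Langer]\label{thm:langer}
Consider slope semistable sheaves of dimension $d$ on the geometric fibres of
$\CB\to\operatorname{Spec}\BBZ$.
\begin{enumerate}
\item Those with a given Hilbert polynomial form a bounded family.
\item Suppose $d\geq2$. Those that satisfy Serre's condition $S_2$, and whose
Hilbert polynomials have given coefficients of $t^d$ and $t^{d-1}$ and
non-negative coefficient of $t^{d-2}$, form a bounded family.
\end{enumerate}
\end{theorem}

In a bounded family only finitely many Hilbert polynomials occur, and the
numbers $h^i$ are bounded. We combine this with two further results.

\begin{theorem}\label{thm:sheaves}
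Let $\beta=-\nu\omega$. Every non-zero object of $\CC_\beta$ is a
Cohen--Macaulay extremal sheaf of slope $\nu$.
\end{theorem}

The proof is given in \S\ref{sec:sheaves}.

\begin{theorem}\label{thm:sharp}
Suppose $p$ exceeds a bound that depends only on $G$ and $e$. For every slope
semistable sheaf $\CF$ of dimension $d$ in $\Coh_e(k)$ there is a slope
semistable sheaf $\CF^\sharp$ in $\Coh_e(k)$ such that
\[
P_{\CF^\sharp}(t)=p^dP_\CF(t/p)\qquad\text{and}\qquad
h^i\big((\Psi\CF)(t)\big)\leq p^m\,h^i\big(\CF^\sharp(t)\big)
\]
for all integers $i$ and $t$.
\end{theorem}

The construction of $\CF^\sharp$ occupies \S\ref{sec:sharp}. The first formula
says that
\begin{equation}\label{eq:scale}
c(\CF^\sharp)=c(\CF),\qquad \nu(\CF^\sharp)=p\,\nu(\CF),\qquad
\Delta_{\CF^\sharp}(t)=p^d\Delta_\CF(t/p).
\end{equation}

We now prove the inequality. It is enough to do so over $k$ for one large $p$.
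Suppose that $\CF$ in $\Coh_e(k)$ is slope semistable of dimension $d$ and that
$\Delta_\CF>0$. Then $d\geq2$. Let $\Sigma$ be the set of slope semistable
sheaves of dimension $d$ in $\Coh_e(k)$ with multiplicity $c(\CF)$ and positive
defect. Let $\Sigma_0$ be the subset of those that satisfy $S_2$ and have slope
in $[0,1)$.

A sheaf $\CG$ in $\Sigma$ embeds in its reflexive hull $\CG^{DD}$, which
satisfies $S_2$, and the quotient has dimension at most $d-2$ (see
\cite[\S1.1]{HL}). Thus $\CG^{DD}$ is slope semistable, it has the same
multiplicity and slope as $\CG$, and $\Delta_{\CG^{DD}}\geq\Delta_\CG$. After
twisting, we obtain a member of $\Sigma_0$ whose defect is at least
$\Delta_\CG$.

The coefficients of a Hilbert polynomial of degree $d$ lie in
$\frac1{d!}\BBZ$, so only finitely many slopes occur in $\Sigma_0$. For $\CG$
in $\Sigma_0$ the coefficient of $t^{d-2}$ in $P_\CG$ is non-negative, because
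$\Delta_\CG>0$. By Theorem~\ref{thm:langer}\,(2), only finitely many defects
occur in $\Sigma_0$. Consequently some $\CG$ has the largest defect in all of
$\Sigma$. But $\Delta_\CG$ is positive and has degree less than $d$, so
\eqref{eq:scale} shows that $\CG^\sharp$ is in $\Sigma$ and that
$\Delta_{\CG^\sharp}>\Delta_\CG$. This contradiction proves
Theorem~\ref{thm:main}\,(1).

Next, let $\CF$ be an extremal sheaf of slope $\nu$ over $\BBC$, and set
$A=A_\beta^+$. For each $p$ define an integer $j$ and a rational number
$\delta$ by
\begin{equation}\label{eq:j}
\delta=j+p\nu,\qquad 0<\delta\leq1.
\end{equation}
As $p$ varies, $\delta$ takes finitely many values. The point
$j\omega/p=\beta+\delta\omega/p$ lies in $A$ for large $p$. The slope
semistable sheaf $(\CF_k)^\sharp(j)$ has Hilbert polynomial
$c(\CF)(t+\delta)^d$. By Theorem~\ref{thm:langer}\,(1), the dimensions of its
cohomology groups are at most some constant $C$ that does not depend on $p$.
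Theorem~\ref{thm:sharp} and \eqref{eq:dim} now give
\[
p^d\,E_{H^i_A(\CF)}(\beta+\delta\omega/p)\leq C
\]
for all $i$ and all large $p$.

Suppose $H^i_A(\CF)\neq0$. Set $r=\ord_\beta H^i_A(\CF)$, and let $Q$ be the
lowest term from Lemma~\ref{lem:pos}. The left-hand side above is asymptotic to
$p^{d-r}\delta^rQ(\omega)$, and $Q(\omega)>0$. Hence $r\geq d$. Thus every
$H_A^i(\CF)$ is in $\CC_\beta$, and so is a sheaf by
Theorem~\ref{thm:sheaves}. The truncation triangles then show that
$H^i_A(\CF)$ is the $i$th cohomology sheaf of $\CF$. Therefore
$\CF=H^0_A(\CF)$ is in $\CC_\beta$. Together with Theorem~\ref{thm:sheaves},
this proves Theorem~\ref{thm:main}\,(2).

Finally, a sequence of objects of $\CC_\beta$ is short exact in $\CA_A$ if and
only if it is short exact in $\Coh_e$, since both conditions say that it
extends to a distinguished triangle. So a stable extremal sheaf is simple in
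$\CC_\beta$. Conversely, let $\CF$ be extremal of slope $\nu$ and not stable.
Then there is an exact sequence $0\to\CF_1\to\CF\to\CF_2\to0$ in which $\CF_1$
and $\CF_2$ are slope semistable of dimension $d$ and slope $\nu$. We have
$\Delta_{\CF_1}+\Delta_{\CF_2}=0$, so both defects vanish by (1). By (2), both
sheaves are in $\CC_\beta$, and $\CF$ is not simple. This proves
Theorem~\ref{thm:main}\,(3).

\section{\texorpdfstring{$W$}{W}-algebras and Kazhdan--Lusztig
cells}\label{sec:cells}

Let $\CW$ be the finite $W$-algebra of $(\fg,e)$, and let $\Gamma_e$ be the
component group of the centralizer of $e$ in $G$.

We recall a result of Bezrukavnikov and Losev. Let $\lambda$ in $X\otimes\BBQ$
be strictly dominant, and consider the large primes $p$ for which
$(p+1)\lambda$ lies in the root lattice. The functor in
Theorem~\ref{thm:bmr}\,(2), for the weight $(p+1)\lambda$, matches the simple
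objects $\CF$ of $\CA_{A_\lambda^+}$ with the simple $\fg_k$-modules of central
character $\lambda$ and $p$-character $\xi$ \cite[\S5.1]{BM}. By
\eqref{eq:dim}, the module attached to $\CF$ has dimension
$p^nE_\CF(\lambda+\lambda/p)$. This is a polynomial in $p$ of degree
$n-\ord_\lambda\CF$. It is shown in \cite[\S5]{BL} that reduction modulo $p$
gives a $\Gamma_e$-equivariant bijection from the finite-dimensional
irreducible $\CW$-modules with central character $\lambda$ to the simple
modules for which this degree is $m$. The bijection multiplies dimensions by
$p^m$.

\begin{corollary}\label{cor:walg}
Let $s$ be a positive rational number. There is a $\Gamma_e$-equivariant
bijection between the stable extremal sheaves of slope $-s$ and the
finite-dimensional irreducible $\CW$-modules with central character $s\omega$.
The module that corresponds to $\CF$ has dimension $|\chi(\CF)|$.
\end{corollary}

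\begin{proof}
Take $\lambda=s\omega$. The degree $n-\ord_\lambda\CF$ equals $m$ exactly when
$\CF$ is in $\CC_\lambda$, so Theorem~\ref{thm:main}\,(3) gives the bijection.
Since $P_\CF(t)=c\,(t-s)^d$, we have
$p^nE_\CF(\lambda+\lambda/p)=p^mcs^d=p^m|\chi(\CF)|$.
\end{proof}

Every regular rational central character has the form $s\omega$ for suitable
$s$ and $\omega$.

Now let $Y_e$ be the set of isomorphism classes of stable sheaves on $\CB_e$
whose Hilbert polynomial is a non-zero multiple of $t^d$. When $e$ is special,
Lusztig attaches to it a two-sided cell $\mathbf c$ in $W$ and a quotient
$\overline\Gamma_e$ of $\Gamma_e$. He also attaches a subgroup $H_\sigma$ of
$\overline\Gamma_e$ to each left cell $\sigma$ in $\mathbf c$ (see
\cite[\S1.3]{LO}).

\begin{corollary}\label{cor:cells}
The set $Y_e$ is finite and does not depend on $\omega$.
\begin{enumerate}
\item $Y_e$ is non-empty if and only if $e$ is special.
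\item If $e$ is special, then there is an isomorphism of $\Gamma_e$-sets
\[
Y_e\cong\coprod_{\sigma\subseteq\mathbf c}\overline\Gamma_e/H_\sigma.
\]
\item If $e$ is special and $\fg$ is of classical type, then the polynomials
$E_\CF$, for $\CF$ in $Y_e$, are the Goldie rank polynomials of the left cells
in $\mathbf c$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, $Y_e$ is the set of simple objects of $\CC_0$, and
this category does not involve $\omega$. Apply Corollary~\ref{cor:walg} with
$s=1$ to the sheaves $\CF(-1)$. This identifies $Y_e$ with the set of
finite-dimensional irreducible $\CW$-modules with the regular integral central
character $\omega$, and $\CF$ corresponds to a module of dimension
$E_\CF(\omega)$. Statements (1) and (2) now follow from the classification of
these modules in \cite[\S1.3, Theorem~1.1]{LO}.

In classical types the dimension of such a module is the Goldie rank of the
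associated primitive ideal \cite{Lo}. So if $g_\sigma$ is the Goldie rank
polynomial of $\sigma$ and $T$ is an indeterminate, then
\[
\prod_{\CF\in Y_e}\big(T-E_\CF(\omega)\big)=
\prod_{\sigma\subseteq\mathbf c}
\big(T-g_\sigma(\omega)\big)^{[\overline\Gamma_e:H_\sigma]}.
\]
The strictly dominant weights $\omega$ are Zariski dense, so this is an
identity of polynomials. Statement (3) follows by unique factorization.
\end{proof}

For $\CF$ in $Y_e$ the polynomial $E_\CF$ is homogeneous of degree $d$. Hence
$E_\CF(\lambda)$ is the integral of $c_1(\CL_\lambda)^d/d!$ over the
fundamental cycle of $\CF$. In type $A$, then, the cycles of the sheaves in
$Y_e$ give the Goldie rank basis of the Springer representation, which the
components fail to do in general \cite{W}. Moreover, in type $A$ an element of
$W$ is specified by a pair of left cells in one two-sided cell. Applying the
corollary to $G\times G$, we see that $W$ parametrizes the stable sheaves of
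top dimension with monomial Hilbert polynomial on the fibres $\CB_e\times\CB_e$
of the Steinberg variety, with one fibre taken for each nilpotent orbit.

The last corollary gives a case in which such a cycle is a single component.
It may be compared with the quantization of square roots of canonical bundles
in \cite{BGKP}.

\begin{corollary}
Let $V$ be a smooth irreducible component of the reduced Springer fibre, and
let $\Theta$ be a line bundle on $V$ whose square is the canonical bundle. Then
$\Theta$ is in $Y_e$. In particular, the class of $\Theta$ is a canonical basis
element and $e$ is special.
\end{corollary}

\begin{proof}
Let $\St$ be the preimage in $\FNt$ of the Slodowy slice at $e$. It is a
symplectic submanifold with trivial normal bundle, and $V$ is Lagrangian in
$\St$. The class of the tangent bundle of $\FNt$ is the pull-back of
$[T\CB]+[T^*\CB]$, which is the class of a trivial bundle. Hence so is
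$[TV]+[T^*V]$. It follows that $\operatorname{ch}_{2i}(TV)=0$ for $i>0$, and so
the $\hat A$-class of $V$ is $1$. By the Riemann--Roch theorem,
$P_\Theta(t)=\int_V\exp(t\,c_1(\CL_\omega))$ is a multiple of $t^d$. A line
bundle on an integral scheme is stable, so $\Theta$ is in $Y_e$.
\end{proof}

For example, the minimal orbit in $\mathfrak{sp}_4$ is not special. Its reduced
Springer fibre is the Hirzebruch surface $\BBF_1$, whose canonical bundle has
no square root.

\section{The objects of \texorpdfstring{$\CC_\beta$}{C} are
sheaves}\label{sec:sheaves}

Here we prove Theorem~\ref{thm:sheaves}. It was conjectured in
\cite[Remark~6]{ABM}, and proved in \cite[\S6]{BL}, that the $t$-structures of
two alcoves that are opposite across a face differ by a perverse equivalence,
with shifts given by the order of vanishing of $E_\CF$. We need only the
smallest term of the filtration, where the order is $d$:
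\begin{equation}\label{eq:perv}
\text{if $\CF$ is in $\CC_\beta$, then $\CF[d]$ is in $\CA_{A_\beta^-}$.}
\end{equation}

Let $\CF$ be a non-zero object of $\CC_\beta$, where $\beta=-\nu\omega$. By
Lemma~\ref{lem:pos}, $P_\CF(t)=c\,(t+\nu)^d$ with $c>0$. So we have to show
that $\CF$ is a Cohen--Macaulay sheaf and that it is slope semistable.

Take $p$ large, and define $j$ and $\delta$ by \eqref{eq:j}. Choose $d+1$
sections of $\CL_\omega$ on $\CB_k$ with no common zero on the Springer fibre.
They define a morphism $f$ from a neighbourhood of that fibre to $\BBP^d_k$,
and $f$ is finite on the fibre. Thus $f_*$ is exact and faithful on coherent
sheaves supported there. Set
\[
\CK=Rf_*\big((\Psi\CF_k)(j)\big).
\]
The point $(j+t)\omega/p=\beta+(\delta+t)\omega/p$ lies in $A_\beta^+$ for
$0\leq t\leq d$, and it lies in $A_\beta^-$ for $-d-2\leq t\leq-2$. By
\eqref{eq:dim} and \eqref{eq:perv},
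\begin{equation}\label{eq:van}
R\Gamma(\CK(t))\text{ is concentrated in degree }
\begin{cases}
0&\text{if }0\leq t\leq d,\\
d&\text{if }-d-2\leq t\leq-2.
\end{cases}
\end{equation}

Let $y$ be a closed point of $\BBP^d_k$. For every integer $a$, the skyscraper
sheaf $k(y)$ has a Koszul resolution whose term in degree $-i$ is a sum of
copies of $\CO(a-i)$, for $0\leq i\leq d$. With $a=d$, \eqref{eq:van} shows
that $\CK\otimes^Lk(y)$ lies in degrees at most $0$. With $a=-2$, it shows that
$\CK\otimes^Lk(y)$ lies in degrees at least $0$. So every derived fibre of
$\CK$ lies in degree zero, and $\CK$ is a vector bundle. Therefore $\Psi\CF_k$
is a Cohen--Macaulay sheaf of pure dimension $d$. By
Theorem~\ref{thm:bmr}\,(1) the same holds for $\CF_k$, and hence for $\CF$.

Now fix a quotient sheaf $\CQ$ of $\CF$ of dimension $d$, and reduce it along
with $\CF$. By \eqref{eq:van} the bundle $\CK(d)$ is $0$-regular, so it is
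globally generated. The same is then true of its quotient
$f_*\big((\Psi\CQ_k)(j+d)\big)$. A sheaf of rank $r>0$ on $\BBP^d$ has slope
$c_1/r+(d+1)/2$ in our normalization, and this is positive when the sheaf is
globally generated. Computing the slope by \eqref{eq:euler}, we find that
\[
0<p\,\nu(\CQ)+j+d=p\,(\nu(\CQ)-\nu)+\delta+d.
\]
This holds for all large $p$, so $\nu(\CQ)\geq\nu$. Thus $\CF$ is slope
semistable, and Theorem~\ref{thm:sheaves} follows.

\section{The construction of
\texorpdfstring{$\CF^\sharp$}{the rescaled sheaf}}\label{sec:sharp}

It remains to prove Theorem~\ref{thm:sharp}. In this section all varieties are
over $k$, and we omit the subscript.

The Gieseker Harder--Narasimhan factors of a slope semistable sheaf $\CF$ all
have the same slope. If the theorem holds for these factors, then the direct
sum of the resulting sheaves serves as $\CF^\sharp$. We may therefore assume
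that $\CF$ is Gieseker semistable.

Set $\CM=\Psi\CF$. Then $\CM$ is Gieseker semistable as an $\CO_\CB$-module.
Otherwise the subsheaf $\CM'$ in Lemma~\ref{lem:hn} would be stable under
$\fg$, and so would have the form $\Psi\CF'$ for a subsheaf $\CF'$ of $\CF$. By
\eqref{eq:euler}, $\CF'$ would violate the purity or the semistability of
$\CF$.

\subsection{The Slodowy slice}

Let $\gamma$ be the cocharacter of $G$ given by the $\mathfrak{sl}_2$-triple of
$e$, and let $\fg=\bigoplus_i\fg(i)$ be the corresponding grading. The form
$\xi$ vanishes on $\fg(i)$ for $i\ne-2$. Let $\fm$ be the sum of
$\bigoplus_{i\leq-2}\fg(i)$ and a Lagrangian subspace of $\fg(-1)$ for the form
$\xi([\cdot,\cdot])$. Then $\fm$ is the Lie algebra of a unipotent group $M$ of
dimension $m$, the form $\xi$ vanishes on $[\fm,\fm]$, and $x^{[p]}=0$ for $x$
in $\fm$.

Let $S$ be the Slodowy slice at $e$ and set $\St=\pi^{-1}(S)$. The action map
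$M\times S\to e+\fm^\perp$ is an isomorphism in characteristic zero
\cite[Lemma~2.1]{GG}, and hence for large $p$. Thus
\begin{equation}\label{eq:slice}
\pi^{-1}(e+\fm^\perp)\cong M\times\St,
\end{equation}
where $M$ acts by left translation on the first factor.

\subsection{A semistable lattice}

Set $O=k[[z]]$ and $K=k((z))$. The sheaf $\DD$ is $G$-equivariant, so we may
transport the $\DD\otimes K$-module $\CM\otimes K$ along $\gamma(z)^{\pm1}$.
Choose the sign so that the resulting module $\CM_K$ has generalized
$p$-character $z^{-2}\xi$. Then
\begin{equation}\label{eq:pchar}
x^p-x^{[p]}-z^{-2p}\xi(x)^p\quad\text{is nilpotent on $\CM_K$ for $x$ in
$\fg$.}
\end{equation}
Since $\CL_\omega$ is equivariant, $\CM_K$ is Gieseker semistable and
$h^i(\CM_K(t))=h^i(\CM(t))$ for all $i$ and $t$.

Let $\fL$ be the $O$-submodule of $K\oplus(\fg\otimes K)$ spanned by
\[
1,\qquad z^2x\quad(x\in\fg),\qquad\text{and}\qquad
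D_x=x-z^{-2}\xi(x)\quad(x\in\fm).
\]
We have $[D_x,z^2y]=z^2[x,y]$ and $[D_x,D_{x'}]=D_{[x,x']}$, so $\fL$ is a Lie
algebra over $O$. It acts on $\CM_K$ by first order operators whose vector
fields are regular on $\CB_O$.

The Lie algebra $\fg$ has a basis of elements with $x^{[p]}=0$ or $x^{[p]}=x$.
By \eqref{eq:pchar}, the corresponding operators $z^2x$ are integral over $O$,
and the operators $D_x$ are nilpotent. The algebra of operators generated by
$\fL$ is spanned by the ordered monomials in a finite spanning set of $\fL$.
Hence it is a finitely generated $O$-module.

A \emph{lattice} is a coherent $\CO_{\CB_O}$-submodule $\Lambda$ of $\CM_K$
with $\Lambda\otimes K=\CM_K$. Let $\CT$ be the category of Gieseker semistable
sheaves on $\CB$ whose Hilbert polynomial is proportional to that of $\CM$,
together with the zero sheaf. It is closed under kernels, cokernels, images,
and extensions. Call a lattice \emph{semistable} if $\Lambda/z\Lambda$ is in
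$\CT$.

\begin{lemma}\label{lem:lattice}
There is a semistable lattice that is preserved by $\fL$.
\end{lemma}

\begin{proof}
Langton's theorem \cite[Theorem~2.B.1]{HL} says that a Gieseker semistable
sheaf on $\CB_K$ has a semistable lattice. Let $\Lambda$ be one, and set
$\Lambda'=\fL\Lambda$, which contains $\Lambda$. We claim that $\Lambda'$ is a
semistable lattice.

By the Leibniz rule, each element of $\fL$ induces an $\CO_{\CB_O}$-linear map
$\Lambda\to\CM_K/\Lambda$. Choose $r$ elements that span $\fL$. For large $N$
the corresponding maps have images in $z^{-N}\Lambda/\Lambda$, and so they
vanish on $z^N\Lambda$. Thus $\Lambda'$ is a lattice, and
$\CQ=\Lambda'/\Lambda$ is the image of a homomorphism
\[
(\Lambda/z^N\Lambda)^{\oplus r}\longrightarrow z^{-N}\Lambda/\Lambda.
\]
Regarded as coherent sheaves on $\CB$, the source and the target are iterated
extensions of $\Lambda/z\Lambda$. So both are in $\CT$. Hence so are $\CQ$ and
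the kernel and cokernel of $z$ on $\CQ$. The exact sequence
\[
0\to\ker(z|_\CQ)\to\Lambda/z\Lambda\to\Lambda'/z\Lambda'\to\CQ/z\CQ\to0
\]
now proves the claim.

It follows that all the lattices
$\Lambda\subseteq\fL\Lambda\subseteq\fL^2\Lambda\subseteq\cdots$ are
semistable. The chain becomes stationary because $\fL$ generates an algebra of
operators that is finite over $O$. Its union is the required lattice.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sharp}}

Let $\Lambda$ be as in Lemma~\ref{lem:lattice} and set
$\CM_0=\Lambda/z\Lambda$. Since $\Lambda$ is flat over $O$, equation
\eqref{eq:euler} and semicontinuity give
\begin{equation}\label{eq:semi}
P_{\CM_0}(t)=p^nP_\CF(t/p)\qquad\text{and}\qquad
h^i(\CM(t))\leq h^i(\CM_0(t)).
\end{equation}

For $x$ in $\fg$, let $\bar x$ be the operator on $\CM_0$ induced by $z^2x$.
These operators are $\CO_\CB$-linear and commute with one another, so they make
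$\CM_0$ a sheaf on $\CB\times\fg^*$. The ideal of $\FNt$ in $\CB\times\fg^*$ is
generated by the kernel of $\CO_\CB\otimes\fg\to T\CB$. A local section of this
kernel acts on a $\DD$-module as a regular function on $\CB$, so its multiple
by $z^2$ acts as zero on $\CM_0$. Thus $\CM_0$ is a sheaf on $\FNt$.
Multiplying \eqref{eq:pchar} by $z^{2p}$ shows that $\bar x-\xi(x)$ is
nilpotent, so $\CM_0$ is in $\Coh_e(k)$. It is Gieseker semistable there,
because it is so as an $\CO_\CB$-module.

For $x$ in $\fm$ we have $z^2x-\xi(x)=z^2D_x$, and so $\bar x=\xi(x)$. Hence
$\CM_0$ is a sheaf on the closed subscheme $M\times\St$ in \eqref{eq:slice},
with set-theoretic support in $\{1\}\times\CB_e$. The operators $D_x$ define a
representation of $\fm$ on $\CM_0$. They satisfy
\[
[D_x,f]=x(f)\qquad\text{and}\qquad[D_x,\bar y]=\overline{[x,y]}
\]
for $f$ in $\CO_\CB$ and $y$ in $\fg$. So $D_x$ is a first order operator on
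$\CM_0$ whose vector field is given by the action of $M$ on the first factor of
$M\times\St$.

Let $\eta\colon M\times\St\to\St$ be the projection. It is finite on the
support of $\CM_0$, so $\eta_*\CM_0$ is coherent. The functions on $M$ and the
operators $D_x$ act $\CO_{\St}$-linearly on $\eta_*\CM_0$. Since $\fm$
trivializes the tangent bundle of $M$, they define an action of the algebra
$D(M)$ of crystalline differential operators on $M$. This is an Azumaya algebra
of rank $p^{2m}$ over its centre \cite[\S2.2]{BMR}. The endomorphism algebra of
$\eta_*\CM_0$ is finite-dimensional, so the action factors through
$D(M)/ID(M)$ for an ideal $I$ of finite codimension in the centre. An Azumaya
algebra over a finite-dimensional commutative $k$-algebra is a matrix algebra.
Therefore $\Mat_{p^m}(k)$ acts unitally on $\eta_*\CM_0$, and
\[
\eta_*\CM_0\cong(\CF^\sharp)^{\oplus p^m}
\]
for a coherent sheaf $\CF^\sharp$ on $\St$ supported on $\CB_e$. We regard
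$\CF^\sharp$ as an object of $\Coh_e(k)$.

The line bundle $\CL_\omega$ is $M$-equivariant, so its restriction to
$M\times\St$ is the pull-back of its restriction to $\St$. Hence
\[
h^i(\CM_0(t))=p^m\,h^i(\CF^\sharp(t))
\]
for all $i$ and $t$. Combined with \eqref{eq:semi} and the equality $n-m=d$,
this gives the two formulas in Theorem~\ref{thm:sharp}.

Finally, suppose that $\eta_*\CM_0$ is not Gieseker semistable. The subsheaf
given by Lemma~\ref{lem:hn} is preserved by the functions on $M$. So it comes
from a subsheaf of $\CM_0$ with the same Hilbert polynomial, contrary to the
semistability of $\CM_0$. Thus $\eta_*\CM_0$ is Gieseker semistable, and so is
its direct summand $\CF^\sharp$. This proves Theorem~\ref{thm:sharp}, and with
it Theorem~\ref{thm:main}.

\end{document}
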